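\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\B}{\mathcal B}
\newcommand{\CA}{\mathcal A}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\ph}{\varphi}
\newcommand{\bs}{\backslash}
\newcommand{\St}{\mathrm{St}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}

\title{Torsion and Ruelle zeta functions of Bruhat--Tits buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fried's formula, which relates the Ruelle zeta function at zero to the torsion, is
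proved for compact quotients of Bruhat--Tits buildings of arbitrary type and dimension.
It extends Hashimoto's class number formula from graphs to higher rank. We use it to
compute the $L^2$-torsion of the building and the exponential growth rate of the
torsion-weighted number of spanning hypertrees. This generalizes McKay's theorem on
regular graphs to Ramanujan complexes of every dimension.

\medskip\noindent
2020 Mathematics Subject Classification: Primary 11M36. Secondary 05E45, 20E42, 22E50,
57Q10.
\end{abstract}

\tableofcontents

\section*{Introduction}

In \cite{Ih} Y. Ihara found a $p$-adic counterpart of the Selberg zeta function. In terms
of a finite connected $(q+1)$-regular graph $X$ its reciprocal is
$$
R(u)=\prod_p\,(1-u^{l(p)}),
$$
where $p$ runs through the primitive closed geodesics and $l(p)$ is the length. Ihara
showed that $R$ is a polynomial. K. Hashimoto \cite{Ha} found the class number formula
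$$
\lim_{u\to1}\frac{R(u)}{(1-u^2)^{b_1(X)}}=\chi(X)\,\kappa(X),
$$
in which $\kappa(X)$ is the number of spanning trees; see also \cite{Bass}. The size of
this number was determined by B. McKay \cite{McK}, and under weaker hypotheses by
R. Lyons \cite{Ly}. Along a sequence of such graphs with few short cycles,
$$
\kappa(X)^{1/v(X)}\longrightarrow q^q\,(q^2-1)^{-(q-1)/2},
$$
where $v(X)$ is the number of vertices.

Over the reals both results have counterparts in every rank. D. Fried \cite{Fr1}
identified the value at zero of the Ruelle zeta function of a hyperbolic manifold with
the torsion, and asked for the same relation in greater generality \cite{Fr2}. For
locally symmetric manifolds it was established by H. Moscovici and R. Stanton \cite{MS}
and by S. Shen \cite{Sh}. The role of McKay's constant is played by the $L^2$-torsion,
whose computation for symmetric spaces was completed by M. Olbrich \cite{Ol}.

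For buildings of higher rank the zeta functions are available. A. Deitmar \cite{D1,D2}
obtained them from Euler--Poincar\'e functions on Levi components of split rank one, and
proved their rationality in the $p$-adic case; see also \cite{DK}. Identities of Ihara's
type were proved by M.-H. Kang and W. Li \cite{KL} for $\mathrm{PGL}_3$ and by Kang and
J.-K. Yu \cite{KY} for $\mathrm{PGL}_n$. For complexes of type $\tilde A_2$, Kang
\cite{Kang} recently expressed the zeta function considered below through edge and
chamber zeta functions. On the combinatorial side G. Kalai \cite{Kal} showed that
spanning trees of higher dimension should be counted with torsion weights; see also
\cite{DKM}. R. Rosenthal and L. Tenenbaum \cite{RT} extended McKay's theorem to random
Steiner complexes, which are locally tree-like. To our knowledge, however, neither
Fried's formula nor the analogue of McKay's constant had been obtained for irreducible
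buildings of higher rank.

In this paper we settle both questions. Theorem \ref{fried} is Fried's formula for all
torsion-free cocompact lattices in simply connected almost simple groups over
non-archimedean local fields, with arbitrary unitary twist. The building replaces the
symmetric space, and the part of the unit sphere bundle is taken by the complex which
A.-M. Aubert \cite{Au} used to define her duality. We compute the torsion of one double
complex in two ways. At a fixed simplex of the building it reduces to the link, and this
yields the torsion. At a fixed simplex at infinity it is governed by the flow towards
that simplex, and this yields the zeta function.

The resulting identity holds for each representation separately, so it can be integrated
against the Plancherel measure. This expresses the $L^2$-torsion of the building as a
finite sum over maximal parabolic subgroups and Iwahori-spherical discrete series. For
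$\mathrm{PGL}_n$ the sum is elementary, and we get McKay's theorem for the Ramanujan
complexes of \cite{LSV}. In dimension two it reads
$$
\Big(\sum_S|H_1(S,\Z)|^2\Big)^{1/v(X)}\longrightarrow
q^{\,q^2+q-2}\,(1-q^{-3})^{-\frac23(q-1)^2(q+1)},
$$
where $S$ runs through the spanning hypertrees of $X$.

\subsection*{Notation}

Let $\K$ be a non-archimedean local field of any characteristic, with residue field of
order $q$. Let $G$ be the group of $\K$-points of a simply connected almost simple group
of $\K$-rank $r\ge1$. Its building $\B$ is a contractible simplicial complex of
dimension $r$. We write $F\le E$ if $F$ is a face of $E$, and $H_F$ for the stabilizer of
$F$ in a subgroup $H$. Since $G$ preserves types, $G_F$ fixes $F$ pointwise. An ordering
of the types gives $G$-invariant orientations and incidence numbers $[E:F]$.

We fix a maximal split torus, its apartment $\A$, a chamber $c\subset\A$, and a minimal
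parabolic subgroup $P_0$ containing the torus. The Haar measure gives volume one to
$I=G_c$. Then $n_F=\vol(G_F)$ is the number of chambers containing $F$.

A parabolic subgroup containing the torus is written $P=MN$. Its opposite is $M\bar N$
and its modulus is $\delta_P(m)=|\det \mathrm{Ad}(m)|_{\mathfrak n}|$. Induction
$\Ind_P^G$ and Jacquet modules $\pi_N$ are {\bf not normalized}. Let $M^1$ be generated
by the compact subgroups of $M$. Then $M/M^1$ is free abelian, and we denote its rank by
$|P|$. For $P\ne G$ let $M'=\ker\delta_P$, and choose $t=t_P\in M$ generating $M/M'$ with
$$
q_P:=\delta_P(t)^{-1}>1 .
$$
If $P$ is maximal then $M'=M^1$. The symbols $\prod_P$ and $\sum_P$ without further
conditions refer to the $r$ maximal parabolic subgroups containing $P_0$.

Dimensions and traces on graded spaces are alternating sums, and determinants are
alternating products. We write $\det'$ for the product of the nonzero eigenvalues.

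Let $C$ be a finite dimensional acyclic complex with a basis, whose differential has
degree $1$ or $-1$. Then $\tau(C)$ denotes the absolute value of its {\bf Reidemeister
torsion}. It is normalized to be $|\det f|^{(-1)^k}$ for an isomorphism
$f:C_k\to C_{k\pm1}$. We use three standard properties \cite{Mi1,Mi2}.
\begin{itemize}
\item[(T1)] The torsion is multiplicative in short exact sequences which respect the
bases. Hence in a double complex with exact rows and columns, the alternating products of
the torsions of the rows and of the columns agree.
\item[(T2)] $\tau(W\otimes L)=1$ if $W$ is a based vector space and $L$ is an acyclic
complex of based free abelian groups.
\item[(T3)] Let $C$ be a finite based free chain complex over $\C[t,t^{-1}]$ with finite
dimensional homology, and let $u\neq0$. Then $C/(1-ut)C$ is acyclic if and only if $1-ut$
is invertible on $H_*(C)$. In that case its torsion is
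$a|u|^b\,|\det(1-ut\mid H_*(C))|^{-1}$, with $a,b$ independent of $u$.
\end{itemize}

\section{Euler--Poincar\'e complexes}

In this section we attach a torsion and a zeta function to a representation of $G$. For
a smooth representation $\pi$ let $C_k(\pi)$ be the space of $G$-equivariant maps from
the $k$-simplices of $\B$ to $\pi$. So $C(\pi)=\bigoplus_{\sigma\le c}\pi^{G_\sigma}$.
This space carries two differentials,
$$
da(E)=\sum_F[E:F]\,a(F),\qquad \partial a(F)=\sum_E[E:F]\,a(E).
$$
They compute the smooth cohomology $H^*(G,\pi)$ and the smooth homology $H_*(G,\pi)$.
Under the pairing $\sum_{\sigma\le c}\langle a(\sigma),a'(\sigma)\rangle/n_\sigma$, the
operator $\partial$ is the transpose of $d$ for the contragredient representation. In
particular $\partial=d^*$ if $\pi$ is unitary. For an admissible unitary $\pi$ we define
the {\bf torsion}
$$
T(\pi)=\prod_{k=0}^{r-1}{\det}'\big(d^*d\mid C_k(\pi)\big)^{(-1)^k}.
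$$

Call a representation of finite length {\bf nonresonant} if none of its constituents has
the cuspidal support of the trivial representation $\one$. The action of the Bernstein
center shows that both differentials are then acyclic. The quotient
\begin{equation}\label{defT}
T(\pi)=\tau(C(\pi),d)\big/\tau(C(\pi),\partial)
\end{equation}
does not depend on the basis, and it agrees with the previous definition when $\pi$ is
unitary. By Casselman's theorem (\cite{Cas}, \cite[Chapters X, XI]{BW}) every irreducible
unitary representation is nonresonant, except for $\one$ and the Steinberg representation
$\St$. The cohomology of $\one$ is $\C$ in degree zero, and $C(\St)$ is $\C$ in degree
$r$.

Let $F$ be a simplex and $P$ a proper parabolic subgroup. Take a ray from an interior
point of $F$ to a point at infinity with stabilizer $P$. We denote by $F^P$ the simplex
whose interior contains an initial open segment of this ray, and we put $F^G=F$. The
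simplex $F^P$ depends only on $F$ and $P$. It satisfies $F\le F^P$ and $(F^P)^P=F^P$.

For $P=MN$ the union of the apartments of $M$ is a subcomplex
$$
Z=Y\times\R^{|P|}\subset\B ,
$$
where $Y$ is the reduced building of $M$. The group $M/M^1$ acts on $\R^{|P|}$ as a
lattice of translations. Let $e\in\R^{|P|}$ be a direction whose endpoint at infinity has
stabilizer $P$. We need the following facts from \cite{BT}.
\begin{itemize}
\item[(B1)] Every $N$-orbit of simplices of $\B$ meets $Z$ exactly once. For $F\subset Z$
one has $P_F=M_FN_F$.
\item[(B2)] For $F\subset Z$ one has $M_{F^P}=M_F$ and $N_{F^P}=N_F$, and there is an
Iwahori factorization $G_{F^P}=N_FM_F\bar N_{F^P}$.
\item[(B3)] Consider a half-apartment in an apartment of $M$ such that $e$ points
strictly inwards along its wall. Then it is the fixed set, in that apartment, of an
element of $N$.
\end{itemize}

The first lemma is a variant of a result of Borel and Casselman \cite{Bo}.

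\begin{lemma}\label{jacquet}
For $\pi$ admissible and $F\subset Z$, the projection $\pi^{G_{F^P}}\to(\pi_N)^{M_F}$ is
bijective.
\end{lemma}

\begin{proof}
It is surjective by (B2) and Jacquet's lemma. Choose a chamber $C\ge F^P$ in $Z$. A vector
in the kernel is fixed by $G_C$. It is killed by the Hecke operator of $G_CaG_C$ if $a$
lies in the split center of $M$ and contracts $N$ strongly enough. But the double cosets
of an Iwahori subgroup are invertible in its Hecke algebra.
\end{proof}

Let $\eta$ be an admissible representation of $M$. Let $C(Y,\eta)$ be the space of
$M^1$-equivariant $\eta$-valued functions on the simplices of the barycentric subdivision
$Y'$ of $Y$. It is finite dimensional. Its two differentials compute $H^*(M^1,\eta)$ and
$H_*(M^1,\eta)$, and both commute with $M/M^1$. So these three graded spaces have the same
virtual character.

\begin{lemma}\label{vanish}
Let $P\ne G$ and let $\eta$ have finite length. Then $\det(1-ut\mid H_*(M',\eta))=1$ in
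each of the following cases:
\begin{itemize}
\item[\rm(a)] $P$ is not maximal;
\item[\rm(b)] $P$ is maximal and $\eta=\Ind_{LU}^M\eta_0$ for a proper parabolic subgroup
$LU$ of $M$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (a) the lattice $\Lambda=M'/M^1$ is nonzero. We use the Hochschild--Serre spectral
sequence and the Koszul complex of $\Lambda$. They show that, as a virtual $t$-module,
$H_*(M',\eta)$ equals $\wedge^*\Lambda_\C\otimes H_*(M^1,\eta)$. Here $t$ acts only on the
second factor, so this virtual module is zero.

In case (b) we have $M=LM^1$, so we may take $t\in L$. Shapiro's lemma and the exactness of
the Jacquet functor give a $t$-equivariant isomorphism
$H^*(M^1,\eta)\cong H^*(L\cap M^1,\eta_0)$. The lattice $(L\cap M^1)/L^1$ is nonzero, and
the argument for (a) applies.
\end{proof}

For an admissible representation $\pi$ of $G$ we define
$$
\zeta(\pi,s)=\prod_P\det\big(1-q_P^{1-s}\,t\mid H_*(M^1,\pi_N)\big).
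$$
By Lemma \ref{jacquet} this equals $1$ unless $\pi^I\neq0$. For maximal $P$ one has
$\St_N=\St_M\otimes\delta_P$. The homology of $M^1$ with coefficients in $\one$, resp.\
$\St_M$, is the trivial $M$-module in degree $0$, resp.\ $r-1$ \cite[X.4]{BW}. Hence
\begin{equation}\label{special}
\zeta(\one,s)=\prod_P(1-q_P^{1-s}),\qquad
\zeta(\St,s)=\prod_P(1-q_P^{-s})^{(-1)^{r-1}}.
\end{equation}

\section{Rationality of the zeta function}

Let $\Ga\subset G$ be a torsion-free cocompact lattice and put $X=\Ga\bs\B$. We write
$|X|$ for the number of chambers of $X$. Let $\ph$ be a finite dimensional unitary
representation of $\Ga$. Let $V$ be the space of smooth functions $f$ on $G$ with
$f(\ga g)=\ph(\ga)f(g)$. It is admissible and unitary, and it decomposes as
$V=\bigoplus_\pi m(\pi)\,\pi$.

Every $\ga\ne1$ in $\Ga$ translates an axis in $\B$. The ends of the axis are stabilized
by opposite parabolic subgroups. So there is a unique $P=MN\supset P_0$ such that $\ga$ is
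conjugate to an element $m\in M$ whose repelling end has stabilizer $P$. We call $P$ the
{\bf type} of $\ga$, and $\|\ga\|=\delta_P(m)^{-1}$ its {\bf norm}. The element $m$ has
fixed points in $Y$, and the union of its axes is $Y^m\times\R^{|P|}$.

The centralizer $\Ga_\ga$ acts freely and cocompactly on this set. Its image in $M/M^1$
therefore has rank $|P|$, and the kernel acts freely and cocompactly on the contractible
complex $Y^m$. It follows that the rational Euler characteristic
$\chi(\Ga_\ga/\langle\ga\rangle)$ is defined \cite{Se}, and that it vanishes if
$|P|\ge2$. This number takes the place of the Fuller index in \cite{Fr2}; in type
$\tilde A_2$ it is the weight used in \cite{Kang}. We define the {\bf Ruelle zeta
function} by
$$
R_\ph(s)=\exp\Big(-\sum_{[\ga]\ne1}\chi(\Ga_\ga/\langle\ga\rangle)\,
\tr\ph(\ga)\,\|\ga\|^{-s}\Big),
$$
the sum being over the conjugacy classes of $\Ga$. For $G=\mathrm{SL}_2(\K)$ and $\ph=1$
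this is Ihara's $R(q^{-s})$.

The next theorem is a form of the Lefschetz formula of \cite{D2,DK}. The method of
isolating the classes of type $P$ by an Euler characteristic of $M$ is that of
\cite{D1,D2}. We include a direct proof, which needs no further hypothesis on $\Ga$ or
$\K$.

\begin{theorem}\label{lef}
The series converges absolutely for $\mathrm{Re}(s)>1$, and
$$
R_\ph(s)=\zeta(V,s)=\prod_{\pi^I\ne0}\zeta(\pi,s)^{m(\pi)}.
$$
In particular $R_\ph(s)$ is a rational function of $q^{-s}$.
\end{theorem}

\begin{proof}
Fix a maximal $P\supset P_0$ and $k\ge1$. After taking logarithms it suffices to show
\begin{equation}\label{trace}
\tr\big(q_P^kt^k\mid C(Y,V_N)\big)=k\sum_{[\ga]}\chi(\Ga_\ga/\langle\ga\rangle)\tr\ph(\ga),
\end{equation}
where $[\ga]$ runs through the classes of type $P$ and norm $q_P^k$. The left hand side is
$$
\sum_E(-1)^{\dim E}\tr\big(q_P^k\,m_E\mid (V_N)^{M^1_E}\big).
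$$
Here $E$ runs through the simplices of $Y'$, modulo $M^1$, which are fixed by some element
$m_E\in t^kM^1$.

Fix $E$ and write $m=m_E$. Let $L\subset Z$ be the line over the barycenter of $E$. Choose
$x\in L$ on no wall transversal to $L$, and put $K=G_x$. The simplex $F$ containing $x$ in
its interior satisfies $F^P=F$. Hence $K$ fixes a neighborhood of $x$ in $L$, and
$K=N_xM_x\bar N_x$ with $M_x=M^1_E$. The element $m$ normalizes $M_x$, contracts $N_x$ and
expands $\bar N_x$. So $KmK/K$ is represented by the $q_P^k$ elements $nm$ with
$n\in N_x/mN_xm^{-1}$. By Lemma \ref{jacquet}, the trace in question is that of the Hecke
operator $\sum_{y\in KmK/K}y$ on $V^K$. This equals the sum of $\tr\ph(\ga)$ over the
$\Ga$-orbits of pairs $(\ga,gK)$ with $g^{-1}\ga g\in KmK$.

We claim that every $h\in KmK$ is $K$-conjugate to an element of $mM_x$, and that the
conjugating element is unique modulo $M_x$. We may assume $h\in Km$. The segments from $x$
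to $hx$ and to $h^{-1}x$ then start along $L$ in opposite directions. So $x$ lies on an
axis of $h$ which agrees with $L$ near $x$. Since $K$ is transitive on the apartments
containing $x$, we can conjugate this axis to $L$. Then $h\in M$ and $hx=mx$, that is,
$h\in mM_x$. An element of $K$ which conjugates one element of $mM_x$ to another preserves
the oriented line $L$, so it lies in $M_x$. This proves the claim.

The left hand side of (\ref{trace}) is therefore the sum of $(-1)^{\dim E}\tr\ph(\ga)$ over
the $\Ga$-orbits of pairs $(\ga,[g,E])$. Here $[g,E]$ is a simplex of $G\times_{M^1}Y'$,
and $g^{-1}\ga g$ lies in $t^kM^1$ and fixes $E$. Such pairs exist exactly for $\ga$ of
type $P$ and norm $q_P^k$.

For a given $\ga=g_0mg_0^{-1}$ the admissible $g$ form the coset $g_0M$. So the simplices
$[g,E]$ are those of $M/M^1\times(Y')^m=\Z\times(Y')^m$. The group $\Ga_\ga$ acts freely on
this complex, and $\ga$ acts by shifting the first factor by $k$. Hence the alternating
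number of $\Ga_\ga$-orbits is
$$
\sum_{E\in\Ga_\ga\bs(Y')^m}\frac{(-1)^{\dim E}\,k}{|(\Ga_\ga/\langle\ga\rangle)_E|}
=k\,\chi(\Ga_\ga/\langle\ga\rangle).
$$
This gives (\ref{trace}). For $\ph=1$ the Hecke operators are nonnegative matrices of
bounded size with row sums $q_P^k$. So the total number of orbits is $O(q_P^k)$, and the
convergence follows.
\end{proof}

\section{The value at zero}

Evaluation at the identity identifies $(C(V),d)$ with the cellular cochain complex of $X$
with coefficients in $\ph$. This is an isometry for the standard inner product, in which
every cell has weight one. Therefore
$$
T(X,\ph):=\prod_{k=0}^{r-1}{\det}'\big(d^*d\mid C^k(X,\ph)\big)^{(-1)^k}
=\prod_\pi T(\pi)^{m(\pi)}.
$$
This is the square of the Reidemeister torsion of $(X,\ph)$, taken with respect to
orthonormal bases of harmonic cochains. The Betti numbers of $(X,\ph)$ vanish except for
$b_0=m(\one)$ and $b_r=m(\St)$. We put
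$$
\nu=\sum_{\text{vertices }\sigma\le c}\frac1{n_\sigma},\qquad
\alpha=\prod_P(q_P-1)\prod_{\sigma\le c}n_\sigma^{(-1)^{\dim\sigma+1}} .
$$

\begin{theorem}\label{fried}
The order of $R_\ph(s)$ at $s=0$ is $(-1)^{r-1}r\,b_r$. The leading term is given by
$$
R^*_\ph:=\lim_{s\to0}\Big|R_\ph(s)\prod_P(1-q_P^{-s})^{(-1)^rb_r}\Big|
=(\alpha/\nu)^{b_0}\;T(X,\ph).
$$
In particular $R_\ph^*=T(X,\ph)$ if $\ph$ has no invariant vectors.
\end{theorem}

We will deduce this from the following local statement.

\begin{proposition}\label{local}
If $\pi$ is nonresonant, then $\zeta(\pi,s)$ is regular at $s=0$ and
$$
|\zeta(\pi,0)|=T(\pi).
$$
\end{proposition}

The proof needs two lemmas. The first one concerns a fixed direction at infinity. Let
$P=MN\ne G$ and let $\eta$ be a representation of $M$ of finite length. By Frobenius
reciprocity and (B1), the space $C(\Ind_P^G\eta)$ consists of the $M$-equivariant maps $a$
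from the simplices of $Z$ to $\eta$. Thus
\begin{equation}\label{frob}
C(\Ind_P^G\eta)=\bigoplus_{F\in M\bs Z}\eta^{M_F}.
\end{equation}

\begin{lemma}\label{flow}
Assume that $\Ind_P^G\eta$ is nonresonant. Choose bases of the spaces $\eta^{M_F}$,
equivariantly under $M$ and such that $F$ and $F^P$ get the same basis. Then $1-q_Pt$ is
invertible on $H_*(M',\eta)$, and
$$
\tau\big(C(\Ind_P^G\eta),\partial\big)^{-1}=\big|\det(1-q_Pt\mid H_*(M',\eta))\big|.
$$
\end{lemma}

\begin{proof}
For real $s$ define an operator on (\ref{frob}) by
$$
\partial_sa(F)=\sum_{E\subset Z}[E:F]\,[N_F:N_E]^{1-s}\,a(E).
$$
By (B1), each simplex of $\B$ containing $F$ is $N_F$-conjugate to a unique simplex of $Z$.
So $\partial_0=\partial$.

Multiplying $a(F)$ by $\vol(N_F)^{s-1}$ turns $\partial_s$ into the ordinary boundary
operator on $M$-equivariant chains of $Z$ with values in $\eta\otimes\delta_P^{s-1}$. After
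a further division by $\vol(M_F)$ this is the complex $C/(1-q_P^{1-s}t)C$, where $C$ denotes
the $M'$-coinvariants of $C_*(Z)\otimes\eta$. The complex $C$ is finite and free over
$\C[t,t^{-1}]$. Its homology is the finite dimensional space $H_*(M',\eta)$. Since
$\partial_0$ is acyclic, (T3) shows that $1-q_Pt$ is invertible on it. It also shows that
$$
\tau(\partial_s)^{-1}=A\,B^s\,\big|\det(1-q_P^{1-s}t\mid H_*(M',\eta))\big|
$$
whenever $\partial_s$ is acyclic, with constants $A,B>0$. We get $A=B=1$ once we know that
$\tau(\partial_s)\to1$ as $s\to+\infty$.

The limit $\partial_\infty$ retains only the pairs $F\le E$ with $N_F=N_E$. For such a pair
we claim that $F^P\le E^P$. We work in an apartment of $M$ containing $E$. It suffices to
show that every closed half-apartment $H\supset E^P$ contains $F^P$. Certainly $H$ contains
$F$, so the assertion is clear unless $e$ points strictly out of $H$. In that case the
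interior of $E$ does not meet the wall of $H$, because $E^P\subset H$. If $F$ lay in the
wall, then (B3) would give an element of $N$ which fixes $F$ but not $E$. So the interior of
$F$ does not meet the wall either, and $F^P\subset H$. The claim follows.

Hence $\partial_\infty$ preserves the filtration by $\dim F^P$. The graded complex is a
direct sum over the $M$-orbits of simplices $E$ with $E=E^P$. The summand for $E$ is spanned
by the faces $F$ with $F^P=E$.

Now $e$ is tangent to such an $E$. Let $J$ be the set of vertices of $E$ whose barycentric
coordinates increase strictly along $e$. It is a nonempty proper subset. We have $F^P=E$ if
and only if $F$ arises from $E$ by deleting a subset of $J$. All these faces have different
types, the same stabilizer $M_E$ and the same basis. So the summand is $\eta^{M_E}$ tensored
with a shift of the augmented integral chain complex of the simplex on $J$. By (T1) and (T2)
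the differential $\partial_\infty$ is acyclic with torsion one. Since the torsion is
continuous on acyclic complexes, the lemma follows.
\end{proof}

Now let $\pi$ be nonresonant. We use the complex of \cite{Au},
$$
\pi=\CA^0\to\CA^1\to\dots\to\CA^r,\qquad
\CA^j=\bigoplus_{P\supset P_0,\ |P|=j}\Ind_P^G\pi_N .
$$
An element $f$ of $\CA^j$ assigns a vector $f(P)\in\pi_N$ to every parabolic subgroup $P$
with $|P|=j$. The parabolic subgroups containing our torus correspond to the cones of the
Weyl fan of $\A$, where $P$ gives a cone of dimension $|P|$. We orient these cones by an
ordering of the types of their rays. The differential of $\CA$ is the sum of the natural
projections between Jacquet modules, taken with the resulting incidence numbers. Each
$\CA^j$ is nonresonant, as $\pi\mapsto\Ind_P^G\pi_N$ preserves cuspidal supports.

Choose a basis of $\pi^{G_\sigma}$ for each $\sigma\le c$, and transport these bases to all
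simplices by $G$. Lemma \ref{jacquet} then gives bases of all the spaces $(\pi_N)^{M_F}$,
and these are as required in Lemma \ref{flow}.

For a face $\sigma$ of $c$ consider the subcomplex
$$
D_\sigma=\bigoplus_{\sigma\le E\le c}\pi^{G_E}\subset(C(\pi),d).
$$
It consists of the $G_\sigma$-equivariant reduced cochains of the link of $\sigma$. By the
Solomon--Tits theorem it is exact except in degree $r$. There its cohomology is
$$
Q_\sigma=\pi^I\Big/\sum_{\sigma\le E<c}\pi^{G_E}.
$$
Choose any basis of $Q_\sigma$. Let $\tau_\sigma$ be the torsion of the acyclic complex
$D_\sigma\to Q_\sigma$, with $Q_\sigma$ placed in degree $r+1$.

\begin{lemma}\label{link}
There are maps $\iota_\sigma:(\CA^r)^{G_\sigma}\to Q_\sigma$ with the following properties.
\begin{itemize}
\item[\rm(a)] The complex $\CA^{G_\sigma}\to Q_\sigma$ is acyclic and has torsion
$\tau_\sigma$.
\item[\rm(b)] For $\sigma'\le\sigma$ the transfer $\sum_{g\in G_{\sigma'}/G_\sigma}g$ induces
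the natural projection $Q_\sigma\to Q_{\sigma'}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $W_\sigma$ be the stabilizer of $\sigma$ in the affine Weyl group. The tangent cone of
$c$ at $\sigma$ is a strict fundamental domain for $W_\sigma$. So the $G_\sigma$-orbits of
parabolic subgroups are represented by the cones $P$ of the Weyl fan with $\sigma^P\le c$. By
Lemma \ref{jacquet},
$$
\CA^{G_\sigma}=\bigoplus_{P:\ \sigma^P\le c}\pi^{G_{\sigma^P}},
$$
and the differential consists of inclusions with incidence signs.

The cones $P$ with $\sigma^P=E$ subdivide the relative interior of the tangent cone of $E$ at
$\sigma$. This is an open cell of dimension $\dim E$. The transpose of subdivision is the
cochain map
$$
j_\sigma:\CA^{G_\sigma}\to D_\sigma,\qquad
j_\sigma f(E)=\sum_{\sigma^P=E,\ |P|=\dim E}\varepsilon(P)f(P),
$$
where $\varepsilon(P)=\pm1$ compares the orientations of $P$ and $E$.

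Filter both sides by $\dim E$. On the graded piece belonging to $E$, the map $j_\sigma$ is the
identity of $\pi^{G_E}$ tensored with the integration of compactly supported integral cochains
over an open cell. The latter is a quasi-isomorphism. By (T1) and (T2) the mapping cone of
$j_\sigma$ is acyclic with torsion one. So (a) holds for the map $\iota_\sigma$ induced by
$j_\sigma$.

Transfers are surjective and transitive. For (b) it therefore suffices to treat the transfer
$f\mapsto f'$ from $I$ to $G_\sigma$. We may assume that $f$ is supported on the $I$-orbit of
one minimal parabolic subgroup $P=MN$ containing the torus. Let $v\in\pi^I$ represent $f(P)$,
so that $\iota_cf=\varepsilon(P)v$. Then $f'$ is supported on the $G_\sigma$-orbit of $P$, and
$f'(P)$ is represented by
$$
v'=\sum_{n\in N_\sigma/N_c}nv .
$$
Write $\sigma^P=wc$ with $w\in W_\sigma$, and lift $w$ to $G_\sigma$. The groups $M_\sigma$
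and $\bar N_{wc}$ fix every chamber of $\A$ which contains $\sigma$. By (B2) we get
$N_\sigma c=G_{wc}c=wIw^{-1}c$. It follows that
$$
w^{-1}v'=T_{w^{-1}}v\in\pi^I,
$$
where $T_w$ is the Hecke operator of $IwI$. The chosen representative of the orbit of $P$ is
$w^{-1}Pw$, and $\varepsilon(w^{-1}Pw)=\det(w)\,\varepsilon(P)$. Hence
$$
\iota_\sigma f'=\det(w)\,\varepsilon(P)\,T_{w^{-1}}v .
$$
For a simple reflection $s\in W_\sigma$ the image of $1+T_s$ is zero in $Q_\sigma$. So
$T_{w^{-1}}v=\det(w)\,v$ in $Q_\sigma$, which gives (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Make $Q=\bigoplus_{\sigma\le c}Q_\sigma$ into a chain complex by means of the natural
projections and the incidence numbers. By Lemma \ref{link} we have a double complex with exact
rows,
$$
(C(\CA^0),\partial)\to\dots\to(C(\CA^r),\partial)\to Q .
$$
The first $r+1$ columns are acyclic, hence so is $Q$. By Lemma \ref{flow} and Lemma
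\ref{vanish}(a), the columns $C(\CA^j)$ with $j\ge2$ have torsion one. Again by Lemma
\ref{flow}, the number $\zeta(\pi,0)$ is finite and nonzero, and $C(\CA^1)$ has torsion
$|\zeta(\pi,0)|^{-1}$. So (T1) gives
$$
\prod_{\sigma\le c}\tau_\sigma^{(-1)^{\dim\sigma}}
=\tau(C(\pi),\partial)\;|\zeta(\pi,0)|\;\tau(Q)^{(-1)^{r+1}}.
$$

We form a second double complex from the rows $D_\sigma\to Q_\sigma$. Its vertical maps are
the inclusions $D_\sigma\subset D_{\sigma'}$ with incidence signs. We add $(C(\pi),d)$ as the
row of the empty face, in dimension $-1$. The last column is again $Q$. Every other column is
a sum of spaces $\pi^{G_E}$, each tensored with the augmented chain complex of the simplex $E$.
These columns are acyclic with torsion one. Thus
$$
\tau(C(\pi),d)^{-1}\prod_{\sigma\le c}\tau_\sigma^{(-1)^{\dim\sigma}}=\tau(Q)^{(-1)^{r+1}}.
$$
The two equations together with (\ref{defT}) give the assertion.
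\end{proof}

\begin{proof}[Proof of Theorem \ref{fried}]
By Theorem \ref{lef} and Proposition \ref{local} only $\one$ and $\St$ remain to be compared.
We have $T(\St)=1$. By (\ref{special}), the factor $\zeta(\St,s)^{b_r}$ is exactly the one
removed in the definition of $R^*_\ph$.

The complex $C(\one)$ is the cochain complex of the simplex $c$, in which the basis vector of
$\sigma$ has squared norm $1/n_\sigma$. Augment it by a unit vector in degree $-1$ which maps
to the constant function $1$. The result is acyclic over $\Z$. So its squared torsion in
orthonormal bases is $\prod_\sigma n_\sigma^{(-1)^{\dim\sigma}}$. On the other hand this
squared torsion equals $\nu^{-1}T(\one)$. Hence $|\zeta(\one,0)|/T(\one)=\alpha/\nu$.
\end{proof}

\section{Spanning hypertrees}

Let $X$ be a finite connected cell complex of dimension $r$ such that $H_k(X,\Z)$ is finite
for $0<k<r$. We write $T(X)=T(X,1)$ and
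$$
w(X)=\prod_{0<k<r}|H_k(X,\Z)|^{(-1)^{r-1-k}} .
$$
A {\bf spanning hypertree} of $X$ is a rationally acyclic subcomplex $S$ which contains the
$(r-1)$-skeleton. The {\bf complexity} of $X$ is
$$
\kappa(X)=\sum_Sw(S)^2 .
$$
For $r=1$ this is the number of spanning trees. For $r=2$ the weight is Kalai's weight
$|H_{r-1}(S,\Z)|^2$. For $r\ge3$ it differs from Kalai's weight by a factor which does not
depend on $S$, since $H_k(S,\Z)=H_k(X,\Z)$ for $k\le r-2$. The following is a version of the
matrix-tree theorem of \cite{Kal,DKM}.

\begin{lemma}\label{tree}
Let $\disc H_r$ be the Gram determinant of the lattice of integral $r$-cycles. Then
$$
\kappa(X)=\big(T(X)/v(X)\big)^{(-1)^{r-1}}=w(X)^2\,\disc H_r(X,\Z).
$$
\end{lemma}

\begin{proof}
The second equation is the formula for the torsion of a complex of lattices in terms of its
homology \cite[\S2.2]{BV}. Applied to a hypertree it gives
$w(S)^2=(T(S)/v(X))^{(-1)^{r-1}}$. The factors of $T(S)$ and $T(X)$ with $k<r-1$ agree. The
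remaining factor is the determinant of $\partial\partial^*$ on the space of
$(r-1)$-boundaries of $X$. By the Cauchy--Binet formula, its value for $X$ is the sum of its
values for all $S$.
\end{proof}

\begin{corollary}
For $X=\Ga\bs\B$ we have the {\bf class number formula}
$$
R_1^*=\alpha\,|X|\;\kappa(X)^{(-1)^{r-1}} .
$$
For $G=\mathrm{SL}_n(\K)$ it takes the form
$$
\lim_{s\to0}\ \frac{|R_1(s)|^{(-1)^n}}{|1-q^{-ns}|^{(n-1)\,b_{n-1}}}
=|\chi(X)|^{(-1)^n}\,\kappa(X).
$$
\end{corollary}

\begin{proof}
The first formula follows from Theorem \ref{fried}, Lemma \ref{tree} and $v(X)=\nu|X|$.

For $G=\mathrm{SL}_n(\K)$ and $M=S(\mathrm{GL}_a\times\mathrm{GL}_{n-a})$ we have
$\delta_P(g_1,g_2)=|\det g_1|^n$. So $q_P=q^n$. The faces $\sigma$ of $c$ are the nonempty
subsets of $\Z/n$. Put $[j]=(q^j-1)/(q-1)$. Then $n_\sigma$ has one factor $[j]$ for each
$i\in\sigma$ with $i+1,\dots,i+j-1\notin\sigma$. For fixed $i$ and $j<n$, the signs
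$(-1)^{\dim\sigma}$ of these faces add up to zero. Hence
$\prod_\sigma n_\sigma^{(-1)^{\dim\sigma}}=[n]^n$, and $\alpha=\beta_n$, where
$$
\beta_n:=\frac{(q-1)^n}{q^n-1}.
$$
Finally $\chi(X)/|X|$ is the sum $\sum_\sigma(-1)^{\dim\sigma}/n_\sigma$. This is the
reciprocal of the Poincar\'e series $(1-q^n)/(1-q)^n$ of the affine Weyl group \cite{Se}, so
\begin{equation}\label{euler}
\sum_{\sigma\le c}\frac{(-1)^{\dim\sigma}}{n_\sigma}=(-1)^{n-1}\beta_n .
\end{equation}
Thus $\alpha|X|=|\chi(X)|$.
\end{proof}

\section{The $L^2$-torsion}

Let $\mu$ be the Plancherel measure of $G$ and put
$$
\rho(\B)=\int\log T(\pi)\,d\mu(\pi).
$$
The $L^2$-torsion \cite{Lu} of a compact quotient $X$ of $\B$ is $\frac12|X|\,\rho(\B)$.

For a maximal parabolic subgroup $P$ let
$$
\chi_P=\sum_E\frac{(-1)^{\dim E}}{n(E)} .
$$
Here $E$ runs through the faces of a chamber of $Y$, and $n(E)$ is the number of chambers of
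$Y$ containing $E$. If $\pi$ is tempered, then by Casselman's criterion \cite[III.2]{Wa} the
eigenvalues $\lambda$ of $t$ on $H_*(M^1,\pi_N)$ satisfy
\begin{equation}\label{tempered}
|\lambda|\le q_P^{-1/2}.
\end{equation}
For an irreducible tempered $\pi\neq\St$ we may therefore define
$$
\Phi(\pi)=\prod_P\Big|\det\Big(\frac{1-q_Pt}{q_P^{1/2}(1-t)}\ \Big|\ H_*(M^1,\pi_N)\Big)\Big|,
$$
and we put $\Phi(\St)=\prod_P(q_P^{1/2}-q_P^{-1/2})^{(-1)^r}$.

\begin{theorem}\label{L2}
We have
$$
\rho(\B)=\frac12\sum_P\chi_P\log q_P+\sum_\pi\deg(\pi)\log\Phi(\pi).
$$
Here $\pi$ runs through the finitely many discrete series representations with $\pi^I\ne0$,
and $\deg(\pi)$ is the formal degree. For $G=\mathrm{SL}_n(\K)$ this gives
$\rho(\B)=(-1)^nh_n(q)$, where
$$
h_n(q)=\frac n2\,\log q\ \sum_{a=1}^{n-1}\beta_a\beta_{n-a}
-(n-1)\,\beta_n\log\big(q^{n/2}-q^{-n/2}\big).
$$
\end{theorem}

\begin{proof}
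Let $e_P(\pi)$ be the virtual dimension of $C(Y,\pi_N)$. By Proposition \ref{local} and
(\ref{special}), every irreducible tempered $\pi$ satisfies
$$
\log T(\pi)=\log|\zeta(\pi,1)|+\frac12\sum_Pe_P(\pi)\log q_P+\log\Phi(\pi).
$$
We integrate the three terms separately.

The first term is the real part of $-\sum_P\sum_{k\ge1}\frac1k\tr(t^k\mid C(Y,\pi_N))$. By
(\ref{tempered}) and Lemma \ref{jacquet} the $k$-th trace is $O(q_P^{-k/2}\dim\pi^I)$. So we
may integrate term by term. As in the proof of Theorem \ref{lef}, each trace is a linear
combination of traces of Hecke operators of double cosets $KmK$ with $m\notin K$. Their
characteristic functions vanish at the identity. By the Plancherel formula the integral is
zero.

Similarly, $e_P(\pi)$ is the alternating sum of $\dim\pi^K$ over the simplices $E$ of $Y'$
modulo $M^1$, with $K=G_x$ as in that proof. The integral of $\dim\pi^K$ is $1/\vol(K)$. By
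(B2), $\vol(K)$ is the number of chambers of $Y$ containing $E$. Collecting the simplices which
subdivide the same face of $Y$, we get $\int e_P\,d\mu=\chi_P$.

Outside the discrete series, almost every tempered $\pi$ is unitarily induced from an
irreducible unitary representation of the Levi component of a maximal parabolic subgroup
\cite{Wa}. For such a $\pi$ and any maximal $P=MN$, the geometric lemma gives a filtration of
$\pi_N$ with two kinds of pieces. Those of the first kind are induced from proper parabolic
subgroups of $M$. They do not contribute to $\Phi(\pi)$, by Lemma \ref{vanish}(b). Those of the
second kind are unitary representations twisted by $\delta_P^{1/2}$. They give eigenvalues
$\lambda=q_P^{-1/2}z$ with $|z|=1$, and for these
$$
\Big|\frac{1-q_P\lambda}{q_P^{1/2}(1-\lambda)}\Big|
=\Big|\frac{1-q_P^{1/2}z}{q_P^{1/2}-z}\Big|=1 .
$$
So $\Phi=1$ almost everywhere outside the discrete series. This proves the first formula.

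For $\mathrm{SL}_n(\K)$ the only discrete series representation with $\pi^I\ne0$ is $\St$. This
follows by restriction from the classification for $\mathrm{GL}_n$ \cite{Ze}. Integrating the
virtual dimension of $C(\pi)$ and using (\ref{euler}), we find $\deg(\St)=\beta_n$. For
$M=S(\mathrm{GL}_a\times\mathrm{GL}_{n-a})$ the same equation gives
$\chi_P=(-1)^n\beta_a\beta_{n-a}$. Since $q_P=q^n$, the second formula follows.
\end{proof}

We finally return to finite complexes. Here we admit any torsion-free cocompact lattice $\Ga$ in
the group $G_{\rm ad}$ of $\K$-points of the adjoint group, so that $\Ga$ need not preserve
types. For $X=\Ga\bs\B$ let $\theta_l(X)$ be the proportion of chambers of $X$ for which the
$l$-neighborhood of a lift to $\B$ does not embed into $X$.

\begin{theorem}\label{mckay}
Let $r\ge2$. There are constants $A,a>0$, depending only on $G$, such that for all $X$ and all
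$l\geq 1$
$$
\Big|\frac{\log T(X)}{|X|}-\rho(\B)\Big|\le A\,\big(e^{-al}+\theta_l(X)\big).
$$
In particular, if a sequence $X_i$ satisfies $\theta_l(X_i)\to0$ for every $l$, then
$$
\lim_{i\to\infty}\frac{\log\kappa(X_i)}{|X_i|}=(-1)^{r-1}\rho(\B).
$$
For lattices in $\mathrm{PGL}_n(\K)$ this limit is $h_n(q)$.
\end{theorem}

\begin{proof}
We follow the usual approximation argument \cite{Lu,BV}, for which we need a uniform spectral
gap. Let $0<k<r$. The Laplacian $\Delta_k=dd^*+d^*d$ on equivariant oriented cochains is
given by a positive element of a unital corner of a matrix algebra over $C^*(G_{\rm ad})$. By
Casselman's theorem, no irreducible unitary representation of $G_{\rm ad}$ has cohomology in
degree $k$. So this element is invertible in every irreducible representation of the corner, and
is therefore invertible. Thus the spectrum of $\Delta_k$ lies in a fixed interval
$[\epsilon,\epsilon^{-1}]$ for all unitary representations.

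Now let $0\le k<r$. The nonzero spectrum of $d^*d$ in degree $k$ is contained in the spectra of
both $\Delta_k$ and $\Delta_{k+1}$. As $r\ge2$, the spectrum of $d^*d$ lies in
$\Sigma=\{0\}\cup[\epsilon,\epsilon^{-1}]$. This holds on every $X$ and on the square summable
cochains of $\B$.

Let $f(0)=0$ and $f=\log$ on $[\epsilon,\epsilon^{-1}]$. This function is analytic near
$\Sigma$. So it is approximated on $\Sigma$ by polynomials $p_j$ of degree $j$, with an error
which decays exponentially in $j$. By the Plancherel formula,
$$
\int\tr\big(p_j(d^*d)\mid C_k(\pi)\big)\,d\mu(\pi)
=\sum_{\sigma\le c,\ \dim\sigma=k}\frac{\langle p_j(d^*d)\sigma,\sigma\rangle_{\ell^2(\B)}}{n_\sigma}.
$$
The trace of $p_j(d^*d)$ on $C^k(X)$ is a sum over the chambers of $X$ of the same expression,
formed with the diagonal entries on $X$. These entries are bounded uniformly in $j$. They agree
with those on $\B$ if the $l$-neighborhood of the chamber embeds and $j$ is at most a small
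fixed multiple of $l$. This gives the estimate.

The hypothesis on the sequence forces $|X_i|\to\infty$, so $\log v(X_i)=o(|X_i|)$. The
remaining assertions now follow from Lemma \ref{tree} and Theorem \ref{L2}.
\end{proof}

The theorem applies to every tower of normal subgroups of finite index with trivial
intersection. In particular it applies to the principal congruence towers of Ramanujan complexes
in \cite{LSV}. For $n=2$ a complex has $(q+1)/2$ chambers per vertex, and
$\exp(\frac{q+1}2h_2(q))$ is McKay's constant. For $n=3$ there are $(q+1)(q^2+q+1)/3$ chambers
per vertex, and we obtain the formula of the introduction.

For example, let $n=3$ and $q=2$. Then $\kappa(X_i)^{1/v(X_i)}\to1024/49=20.89\ldots$ A spanning
hypertree of a complex with $v$ vertices consists of $6v+1$ of the $7v$ triangles. So the number
of hypertrees grows at most like $(7^7/6^6)^v=(17.65\ldots)^v$. Hence the mean of
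$|H_1(S,\Z)|^2$ over all spanning hypertrees grows exponentially with $v$.

\end{document}
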